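\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\Prob{{\rm Prob}}

\begin{document}

\title{Ergodic foliations on amenable coverings of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
We determine which groups occur as deck groups of ergodic periodic
translation flows.

\begin{theorem}
{\rm (a)} A finitely generated group $G$ is amenable if and only if some
compact translation surface has a regular unramified covering with deck
group $G$ on which the vertical flow is ergodic.

{\rm (b)} A second countable locally compact group $G$ is amenable and has a
finitely generated dense subgroup if and only if there are an interval
exchange $T:I\to I$ and a step function $\varphi:I\to G$, both with finitely
many intervals, such that $(x,g)\mapsto(Tx,\varphi(x)g)$ is ergodic for the
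product of the Lebesgue and Haar measures.
\end{theorem}

If the foliation is allowed to be nonorientable, one can prescribe the
covering itself.

\begin{theorem}
Let $\hat S\to S$ be a regular covering of a closed oriented surface of
positive genus. There is a half translation structure on $S$ whose vertical
foliation is ergodic on $\hat S$ if and only if the deck group is amenable.
The structure can be chosen with at most four points of angle $\pi$.
\end{theorem}

{\bf Flat surfaces and suspensions.} By a {\it half translation structure}
on $S$ we mean the flat metric and the vertical foliation of a nonzero
quadratic differential with at most simple poles. The poles are the points
of angle $\pi$. The unit vertical vectors form, after completion, a
translation surface $M$ which is a branched double covering of $S$, possibly
disconnected. It carries the {\it vertical flow}.

Let $\Gamma$ be the deck group of the universal covering $\tilde S\to S$.
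A {\it $\Gamma$-space} is a standard $\sigma$-finite measure space $Y$ with a
measure preserving action of $\Gamma$. Put $S_Y=(\tilde S\times Y)/\Gamma$
and let $M_Y$ be the pullback of this bundle to $M$. The foliation lifts to
$S_Y$ and the flow lifts to $M_Y$. They are called {\it ergodic} if every
measurable union of leaves, respectively orbits, is null or conull. Every
covering of $S$ is of the form $S_Y$, where $Y$ is a fibre with the counting
measure.

For a probability measure $\mu$ on $\Gamma$, a function
$\psi\in L^\infty(Y)$ is {\it $\mu$-harmonic} if
$\psi(y)=\sum_h\mu(h)\psi(hy)$. We deduce Theorems 1 and 2 from the fact that
every random walk on $\Gamma$ can be imitated by a foliation.

\begin{theorem}
Let $S$ be a closed oriented surface of positive genus and $\mu$ any
probability measure on $\Gamma$. There is a half translation structure on
$S$, with at most four points of angle $\pi$, which has the following
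property. For every $\Gamma$-space $Y$, the space of bounded flow invariant
functions on $M_Y$ is linearly isometric to the space of bounded
$\mu$-harmonic functions on $Y$. The isometry sends $1$ to $1$ and commutes
with the automorphisms of the $\Gamma$-space $Y$.
\end{theorem}

For a regular covering this identifies the space of ergodic components with
the Poisson boundary of the walk. No condition on the support or the moments
of $\mu$ is needed.

Here is an outline of the proof. We mark four points on $S$ and obtain the
foliation as a limit of curves surrounding two of them. Such curves lift to
closed curves on $\tilde S$. We replace a curve by two disjoint curves that
both follow it closely, join these along an arbitrary element
$h\in\Gamma$, and merge them in any proportion we like. This multiplies the
distribution of the lifted curve by $(1-t)+th$. Products of such factors
approximate $e^{\mu-1}$, which is one step of the walk in continuous time.

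{\bf Remarks}. Zimmer [Zi] proved that a group with an ergodic cocycle over
a single transformation is amenable. The converse for measurable cocycles is
due to Herman (see [AW]) and to Golodets and Sinelshchikov [GS]. A step
function over an interval exchange has only finitely many parameters, and
to our knowledge the converse was open in this setting. Most known results
concern abelian groups; see [PS], [HW], [RT] for ergodicity and [FU] for its
failure. The closest work is that of Hooper [Ho]. For surfaces given by
Thurston's construction he relates ergodic measures to extremal positive
eigenfunctions on a graph, and he treats nilpotent deck groups in this way.
On a periodic surface his condition for the ergodicity of the area amounts
to the absence of nonconstant bounded harmonic functions for a walk of
bounded range. This fails for some amenable groups, such as
$(\mathbb Z/2)\wr\mathbb Z^3$, see [KV].

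Several of our tools have earlier versions. Points of angle $\pi$, together
with a product of twists acting trivially on the deck group, were used by
Panov [Pa] to get a dense leaf in the plane. Fast approximation by periodic
systems is the method of [AK]. The link between such constructions and
boundaries of random walks appears in [CW]. For the group $\mathbb R$,
compound Poisson laws are compared with products of two-point laws in [BV].

\section{Construction of the lamination}

{\bf Belts.} Fix a set $P\subset S$ of four points and a complete hyperbolic
metric of finite area on $\Sigma=S\setminus P$. Let $\tilde\Sigma$ be the
preimage of $\Sigma$ in the plane $\tilde S$. The preimages of the points of
$P$ are called {\it marked}. All discs below are closed, smoothly embedded,
and have no point of $P$ on the boundary.

Take a disc in $S$ containing exactly two points of $P$. The boundary of any
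of its lifts to $\tilde S$ is called a {\it belt}. Two belts are
{\it complementary} if their discs in $S$ are disjoint. So if $\alpha,\beta$
are complementary, then $\alpha,h\beta$ are complementary for every
$h\in\Gamma$.

A {\it patch} is the interior of a lift of a disc containing all of $P$. A
patch projects injectively to $S$. Hence every smooth Jordan curve in a patch
that avoids the marked points and surrounds exactly two of them is a belt.
Dehn twists supported in a patch send its belts to belts, and its
complementary pairs to complementary pairs.

\begin{lemma} Any two complementary belts lie in a common patch.
\end{lemma}

Proof. Let the belts bound lifts $\tilde A,\tilde B$ of disjoint discs
$A,B$. Join $\partial A$ to $\partial B$ by an embedded arc $c$ with interior
outside $A\cup B$. Its lift starting on $\tilde A$ ends on some lift
$\tilde B'$ of $B$. The map $\pi_1(S\setminus A)\to\pi_1(S)$ is onto. So
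there is a loop in $S\setminus A$, based at the centre of $B$, which lifts to
a path from $\tilde B'$ to $\tilde B$.

Shrink $B$, carry it along this loop and expand it again. This extends to an
isotopy $H_s$ of $S$ fixed on $A$, with $H_0={\rm Id}$ and $H_1(B)=B$. The
lifted isotopy fixes $\tilde A$ and takes $\tilde B'$ to $\tilde B$. Thus
$H_1(c)$ is an embedded arc with interior outside $A\cup B$, and one of its
lifts joins $\tilde A$ to $\tilde B$. A regular neighbourhood of
$A\cup H_1(c)\cup B$ is a disc, and one of its lifts gives the patch.
\hfill $\square$

{\bf Measures on belts.} Let $X$ and $\tilde X$ be the unit tangent bundles
of $\Sigma$ and $\tilde\Sigma$, so that $X=\tilde X/\Gamma$. On both we use
the distance $d=\min(1,\hbox{Sasaki distance})$. The geodesic flow $\phi_t$
is $e^{|t|}$-Lipschitz.

For probability measures $\nu,\nu'$ let $W(\nu,\nu')$ be the infimum of
$\int d$ over all their couplings. This is a complete metric which induces
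weak convergence. If $F$ is an $L$-Lipschitz map to a Banach space, we write
$\nu(F)=\int F\,d\nu$. Then
\begin{equation}\label{lip}
\|\nu(F)-\nu'(F)\|\le L\,W(\nu,\nu').
\end{equation}

We regard the set $\Prob(\Gamma)$ of probability measures on $\Gamma$ as a
subset of the convolution algebra $\ell^1(\Gamma)$. It acts on probability
measures on $\tilde X$ by $\kappa\nu=\sum_h\kappa(h)h_*\nu$, and
\begin{equation}\label{conv}
W(\kappa\nu,\kappa\nu')\le W(\nu,\nu'),\qquad
W(\kappa\nu,\kappa'\nu)\le\|\kappa-\kappa'\|_1 .
\end{equation}

The projection of a belt $\gamma$ is an essential nonperipheral simple curve
in $\Sigma$. So $\gamma$ is isotopic in $\tilde\Sigma$ to a closed geodesic
$\gamma^*$, which is a belt around the same two marked points. The two
orientations of $\gamma^*$ are two periodic orbits in $\tilde X$. Let
$\nu_\gamma^+,\nu_\gamma^-$ be the invariant probability measures on them, and
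put $\nu_\gamma=\frac12(\nu_\gamma^++\nu_\gamma^-)$.

Call two belts {\it linked} if exactly one marked point lies inside both.
Their geodesics must cross, because the insides of disjoint Jordan curves are
nested or disjoint.

\begin{lemma}
Let $\alpha_1,\dots,\alpha_k$ be one belt or two complementary belts in a
patch, and let $\delta$ be a belt in this patch linked with each $\alpha_i$.
Let $w_i>0$ be the length of $\alpha_i^*$ times the number of its crossings
with $\delta^*$. Let $\delta_n$ be obtained from $\delta$ by $a_i(n)$ left
Dehn twists about each $\alpha_i$, where
$$a_i(n)\to\infty,\qquad \frac{a_i(n)w_i}{\sum_j a_j(n)w_j}\to t_i .$$
Then both $\nu^+_{\delta_n}$ and $\nu^-_{\delta_n}$ converge to
$\sum_i t_i\nu_{\alpha_i}$.
\end{lemma}

Proof. Orient $\delta$ in either way. The geodesics $\alpha_i^*$ are simple
and disjoint. So $\delta_n$ is freely homotopic to the broken geodesic that
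follows $\delta^*$ and, at each crossing with $\alpha_i^*$, turns left and
goes $a_i(n)$ times around $\alpha_i^*$ before continuing. Since $\alpha_i^*$
separates the plane, half of the crossings are inward and half are outward.
Hence the two orientations of $\alpha_i^*$ are used equally often.

Lift the broken geodesic to the hyperbolic plane. It consists of long
segments, lying on lifts of the $\alpha_i^*$, and short segments between them.
Two consecutive long segments lie on different axes of a discrete group, and
such axes have no common endpoint. Extend the two segments to rays, away from
the short segment that joins them. The resulting path is a quasigeodesic. Up
to isometry there are finitely many such paths, and they do not depend
on $n$.

Thus the lift is a local quasigeodesic with fixed constants, on a scale that
tends to infinity. By the local-to-global principle and the stability of
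quasigeodesics [CDP, Ch.~3], for large $n$ it is a quasigeodesic with fixed
constants and stays at a bounded distance from a lift of $\delta_n^*$.
In particular, the length of $\delta_n^*$ is $\sum a_i(n)w_i+O(1)$.

Two geodesic segments whose endpoints are at a bounded distance have
$\varepsilon$-close tangent vectors outside end pieces of length at most
$C(\varepsilon)$. So, after removing parts of bounded total length, we can
match the orbit of $\delta_n^*$ with the long segments, preserving length and
moving vectors by at most $\varepsilon$. Let $n\to\infty$ and then
$\varepsilon\to0$. \hfill $\square$

{\bf Averaging over the group.} Denote by $Z$ the $W$-closure of the set of
measures $\nu_\gamma$, where $\gamma$ runs over all belts. For
$\mu\in\Prob(\Gamma)$ put
$$p=e^{\mu-1}=e^{-1}\sum_{k\ge0}\frac{\mu^k}{k!}\in\Prob(\Gamma).$$

\begin{lemma}
For every belt $\gamma$ and every $\varepsilon>0$ there is a belt $\gamma'$
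such that $W(\nu_{\gamma'}^+,p\nu_\gamma)<\varepsilon$ and
$W(\nu_{\gamma'}^-,p\nu_\gamma)<\varepsilon$.
\end{lemma}

Proof. We use two operations on belts.

{\it Merging.} If $\alpha,\beta$ are complementary, then
$(1-t)\nu_\alpha+t\nu_\beta\in Z$ for all $t\in[0,1]$. Indeed, by Lemma 4 they
lie in a patch. Take a belt in this patch surrounding one marked point inside
$\alpha$ and one inside $\beta$, and apply Lemma 5 with $k=2$.

{\it Splitting.} For every belt $\gamma$ there are complementary belts
$\alpha_n,\beta_n$ such that all four measures
$\nu^\pm_{\alpha_n},\nu^\pm_{\beta_n}$ tend to $\nu_\gamma$. Indeed, take a
patch containing $\gamma$, and in it two complementary belts, each linked with
$\gamma$. Apply $n$ twists about $\gamma$ to both and use Lemma 5 with $k=1$.

Now let $h\in\Gamma$. Split $\gamma$, and then merge $\alpha_n$ with
$h\beta_n$. Letting $n\to\infty$ we get
$$\big((1-t)+th\big)\nu_\gamma\in Z .$$
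By (\ref{conv}), the set of $\kappa\in\Prob(\Gamma)$ with $\kappa Z\subset Z$
is a closed semigroup, and it contains all the measures $(1-t)+th$. If $\mu$
is supported on $h_1,\dots,h_r$, this semigroup contains
$$\Big(\prod_{j=1}^r\Big(1+\frac{\mu(h_j)}{n}(h_j-1)\Big)\Big)^n
=\Big(1+\frac{\mu-1}{n}+O(n^{-2})\Big)^n ,$$
and these measures converge to $e^{\mu-1}$ in $\ell^1(\Gamma)$. By continuity
the semigroup contains $e^{\mu-1}$ for every $\mu$.

So $p\nu_\gamma\in Z$. Choose a belt $\delta$ with
$W(\nu_\delta,p\nu_\gamma)<\varepsilon$, split it, and take
$\gamma'=\alpha_n$ for large $n$. \hfill $\square$

{\bf Passing to the limit.} Fix $\mu$ and any belt $\gamma_0$. We construct
belts $\gamma_n$ by induction, and write $\nu_n,\nu_n^\pm$ for their measures
and $\ell_n$ for the length of $\gamma_n^*$.

Suppose that $\gamma_n$ is chosen. The translates $h\gamma_n^*$,
$h\in\Gamma$, form a disjoint locally finite family. So there is a compactly
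supported Lipschitz function $f_n$ on $\tilde X$ with $\nu_n(f_n)=1$ which
vanishes over $h\gamma_n^*$ for all $h\ne1$. The map
\begin{equation}\label{bump}
\tilde X\to\ell^1(\Gamma),\qquad x\mapsto\sum_h f_n(h^{-1}x)\,h
\end{equation}
is $L_n$-Lipschitz for some $L_n$. Choose $\varepsilon_n>0$ so that
\begin{equation}\label{eps}
(e^{\ell_n}+L_n)\,\varepsilon_n\le2^{-n},
\end{equation}
and so that $\varepsilon_n\le\varepsilon_{n-1}/2$ if $n>0$. By Lemma 6 we can
choose $\gamma_{n+1}$ with
\begin{equation}\label{step}
W(\nu_{n+1}^\pm,p\nu_n)<\varepsilon_n,\qquad\hbox{and hence}\qquad
W(\nu_{n+1},p\nu_n)<\varepsilon_n .
\end{equation}

Let $m_n$ be the projection of $\nu_n$ to $X$. The projection of $p\nu_n$ is
also $m_n$. Therefore the measures $m_n$ converge to a flow invariant
probability measure $m$, and
\begin{equation}\label{limit}
W(m_n,m)\le2\varepsilon_n .
\end{equation}

A compactly supported measured geodesic lamination of length one on $\Sigma$
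defines a probability measure on $X$, namely the transverse measure times
length, divided equally between the two orientations. These measures form a
compact set [PH], and this set contains all the $m_n$. So $m$ is the measure
of such a lamination $\lambda$. Note that no $\Gamma$-space has entered the
construction.

\section{Proofs of the theorems}

{\bf Two seminorms.} Let $Y$ be a $\Gamma$-space. The group $\Gamma$ acts on
$L^1(Y)$ by $(hu)(y)=u(h^{-1}y)$, and this extends to an action of
$\ell^1(\Gamma)$. For $u\in L^1(Y)$ put
$$|u|_\mu=\lim_{n\to\infty}\|p^nu\|_1 .$$
For a measure preserving flow $\phi_t$ on a $\sigma$-finite space and an
integrable function $F$ put
$$A_TF=\frac1T\int_0^TF\circ\phi_t\,dt,\qquad
|F|_\phi=\lim_{T\to\infty}\|A_TF\|_1=\inf_{T>0}\|A_TF\|_1 .$$
The first limit exists by monotonicity. The second exists and equals the
infimum because $T\|A_TF\|_1$ is subadditive. Both are seminorms bounded by
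the $L^1$ norm. We recall their duals.

\begin{lemma}
The dual of $(L^1,|\cdot|_\phi)$ is the space of bounded invariant functions.
The dual of $(L^1(Y),|\cdot|_\mu)$ is the space of bounded $\mu$-harmonic
functions. In both cases the dual norm is the $L^\infty$ norm. Moreover,
$|pu-u|_\mu=0$ for all $u$.
\end{lemma}

Proof. If $\Phi$ is invariant, then $\int\Phi F=\int\Phi A_TF$, so
$|\int\Phi F|\le\|\Phi\|_\infty|F|_\phi$. Conversely, a functional bounded by
$C|\cdot|_\phi$ is given by a function $\Phi$ with $\|\Phi\|_\infty\le C$.
This function is invariant, since
$\|A_T(F\circ\phi_t-F)\|_1\le2|t|\,\|F\|_1/T$.

In the same way, if $\psi$ is harmonic, then $\int\psi u=\int\psi\,p^nu$. For
the converse we need $|\mu u-u|_\mu=0$. Write $p^n=\sum_k q_n(k)\mu^k$, where
$q_n(k)=e^{-n}n^k/k!$. This sequence is unimodal in $k$, so
$$\|p^n(\mu-1)\|_1\le2\max_kq_n(k)\to0 .$$
The last claim follows because $p-1=(\mu-1)b$ for some $b\in\ell^1(\Gamma)$.
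\hfill $\square$

{\bf Invariant functions of the lamination.} Consider the bundle
$X_Y=(\tilde X\times Y)/\Gamma$ with the lifted geodesic flow. Give it the
measure which is locally the product of $m$ and the measure of $Y$. An
integrable function on $X_Y$ is a map $F:\tilde X\to L^1(Y)$ with
$F(hx)=hF(x)$. The function $\|F(x)\|_1$ descends to $X$, and the norm of $F$
is its integral against $m$.

Let $\mathcal L$ be the space of such maps that are Lipschitz. They are
bounded, since $d\le1$. The space $\mathcal L$ contains the maps
$x\mapsto\sum_hf(h^{-1}x)\,hu$, where $u\in L^1(Y)$ and $f$ is Lipschitz with
compact support. Hence it is dense in $L^1(X_Y)$. Let $E$ be the Banach space
obtained as the Hausdorff completion of $(L^1(Y),|\cdot|_\mu)$.

\begin{lemma}
For $F\in\mathcal L$ the limit $\Theta F=\lim\nu_n(F)$ exists in $E$, and
$|\Theta F|_\mu=|F|_\phi$. The image of $\Theta$ is dense in $E$.
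\end{lemma}

Proof. Let $F$ be $L$-Lipschitz and put $u_n=\nu_n(F)$. By equivariance
$(p\nu_n)(F)=pu_n$. So (\ref{lip}) and (\ref{step}) give
$\|u_{n+1}-pu_n\|_1\le L\varepsilon_n$. Since $p$ is a contraction,
\begin{equation}\label{cauchy}
\|u_{n+k}-p^ku_n\|_1\le2L\varepsilon_n\qquad\hbox{for all }k\ge0 .
\end{equation}
By Lemma 7 this implies $|u_{n+k}-u_n|_\mu\le2L\varepsilon_n$. Hence
$\Theta F$ exists and
\begin{equation}\label{error}
|\Theta F-u_n|_\mu\le2L\varepsilon_n .
\end{equation}
From (\ref{cauchy}) we also get
$\|u_{n+k}\|_1\le\|u_n\|_1+2L\varepsilon_n$, so $a=\lim\|u_n\|_1$ exists.
Letting $k\to\infty$ in (\ref{cauchy}), we see that $|u_n|_\mu$ differs from
$a$ by at most $2L\varepsilon_n$. Thus $|\Theta F|_\mu=a$.

Next we show that $|F|_\phi=a$. The function $x\mapsto\|A_TF(x)\|_1$ descends
to an $Le^T$-Lipschitz function on $X$. Since $\nu_n$ is flow invariant,
$$\int\|A_TF(x)\|_1\,dm_n\ge\|\nu_n(A_TF)\|_1=\|u_n\|_1 .$$
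Letting $n\to\infty$ with $T$ fixed, and then taking the infimum over $T$, we
get $|F|_\phi\ge a$.

For the opposite inequality take $T=\ell_n$. On the two periodic orbits of
$\gamma_n^*$ the map $A_TF$ takes the constant values $\nu_n^+(F)$ and
$\nu_n^-(F)$. By (\ref{step}) both are within $2L\varepsilon_{n-1}$ of $u_n$.
Together with (\ref{limit}) this gives
$$|F|_\phi\le\int\|A_{\ell_n}F(x)\|_1\,dm
\le\|u_n\|_1+2L\varepsilon_{n-1}+2Le^{\ell_n}\varepsilon_n .$$
By (\ref{eps}) the right hand side tends to $a$.

Finally, given $u\in L^1(Y)$ and $n$, put $F(x)=\sum_hf_n(h^{-1}x)\,hu$. Then
$\nu_n(F)=u$ by the choice of $f_n$, and $F$ is $L_n\|u\|_1$-Lipschitz by
(\ref{bump}). From (\ref{error}) and (\ref{eps}) we get
$|\Theta F-u|_\mu\le2^{1-n}\|u\|_1$. So the image is dense. \hfill $\square$

{\bf Proof of Theorem 3.} By Lemmas 7 and 8, the adjoint of $\Theta$ is a
linear isometry from the bounded $\mu$-harmonic functions on $Y$ onto the
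bounded invariant functions on $X_Y$. It commutes with the automorphisms of
$Y$ because $\Theta$ does. It sends $1$ to $1$ because
$$\int_Y\nu_n(F)=\int_X\Big(\int_YF(x)\Big)dm_n\ \longrightarrow\
\int_{X_Y}F .$$

Taking for $Y$ a single point, we see that $m$ is ergodic. A closed leaf of
$\lambda$ would give two different periodic orbits of positive measure, so
$\lambda$ has no closed leaves.

It remains to replace the lamination by a foliation. We use two classical
facts. First, $\lambda$ is obtained by straightening the vertical foliation
of a quadratic differential on $S$ which is holomorphic on $\Sigma$ and has at
most simple poles at $P$; see [HM], and [Ga] for punctured surfaces. Second,
when there are no closed leaves, straightening is a bijection between the
leaves of the foliation and the leaves of $\lambda$ in the universal covering
of $\Sigma$, up to sets of transverse measure zero. This bijection is
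$\pi_1(\Sigma)$-equivariant and preserves the transverse measure; see [Le],
[PH].

A bounded invariant function on $X_Y$ or on $M_Y$ is the same thing as a
bounded $\pi_1(\Sigma)$-invariant function on the product of $Y$ with the
corresponding space of oriented leaves. Here $\pi_1(\Sigma)$ acts on $Y$
through $\Gamma$. So $X_Y$ and $M_Y$ have the same bounded invariant
functions. \hfill $\square$

{\bf A criterion for ergodicity.} Let $L^1_0(Y)$ be the space of integrable
functions on $Y$ with zero integral.

\begin{lemma} For a $\Gamma$-space $Y$ the following are equivalent.

{\rm (i)} For some half translation structure on $S$ the foliation of $S_Y$
is ergodic.

{\rm (ii)} For every $u\in L^1_0(Y)$ we have
$\inf\{\|\kappa u\|_1:\kappa\in\Prob(\Gamma)\}=0$.

{\rm (iii)} For some half translation structure on $S$ with at most four
points of angle $\pi$ the flow on $M_Y$ is ergodic.
\end{lemma}

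Proof. Clearly (iii) implies (i).

Assume (i) and let $u\in L^1_0(Y)$. Take a Borel fundamental domain
$\Delta\subset\tilde S$ and put $F(x)=hu$ for $x\in h\Delta$. This is an
integrable function on $S_Y$ with zero integral, and we pull it back to $M_Y$.
Let $\iota$ be the involution of $M_Y$ that reverses the vertical vector. If
$\Phi$ is bounded and flow invariant, then $\Phi+\Phi\circ\iota$ is constant
by (i). Since $F\circ\iota=F$, we get $\int\Phi F=0$. By Lemma 7 and the
Hahn--Banach theorem, $\|A_TF\|_1\to0$. Every value of $A_TF$ has the form
$\kappa u$ with $\kappa\in\Prob(\Gamma)$, and (ii) follows.

Assume (ii). By Theorem 3 it is enough to find a measure $\mu$ all of whose
bounded harmonic functions on $Y$ are constant. We use the argument of
Rosenblatt [Ro] and Kaimanovich and Vershik [KV] in its Baire category form.
Note that one $\kappa$ can make any finite set of elements of $L^1_0(Y)$
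small. Indeed, make the first element small, then the image of the second,
and so on; later steps do not increase norms.

For $u\in L^1_0(Y)$ and $\varepsilon>0$ consider the open set
$$O(u,\varepsilon)=\{\mu\in\Prob(\Gamma):\ \|\mu^nu\|_1<\varepsilon
\hbox{ for some }n\}.$$
It is dense. To see this, fix $\mu$ and $0<\eta<1$. Choose $n$ with
$(1-\eta)^n\|u\|_1<\varepsilon/2$, and then $\kappa$ with
$\|\kappa\mu^ju\|_1<\varepsilon/2$ for $0\le j<n$. In the expansion of
$((1-\eta)\mu+\eta\kappa)^nu$, every word other than $\mu^nu$ ends in
$\kappa\mu^ju$ for some $j<n$. So $(1-\eta)\mu+\eta\kappa$ lies in
$O(u,\varepsilon)$.

The space $L^1_0(Y)$ is separable. By Baire's theorem there is $\mu$ with
$\inf_n\|\mu^nu\|_1=0$ for a dense set of $u\in L^1_0(Y)$, and hence for all
of them. A bounded $\mu$-harmonic function then annihilates $L^1_0(Y)$, so it
is constant. \hfill $\square$

{\bf Proofs of Theorems 1 and 2.} We use the Reiter--Glicksberg
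characterization of amenability [Gr, \S3.7]: a locally compact group $G$ with
its left Haar measure is amenable if and only if, for every $u\in L^1_0(G)$,
the closed convex hull of the left translates of $u$ contains $0$.

Let $\rho:\Gamma\to G$ be a homomorphism with dense image, and let $\Gamma$
act on $Y=G$ by left multiplication. Translation is continuous in $L^1(G)$.
So condition (ii) of Lemma 9 holds exactly when $G$ is amenable. When $G$ is
the deck group of $\hat S\to S$, we have $S_Y=\hat S$, and this proves
Theorem 2. It also proves that ergodicity implies amenability in
Theorem 1(a).

Now let $G$ be amenable, with a dense subgroup generated by $r\ge1$ elements.
Take $S$ of genus $r$. Then $\Gamma$ maps onto the free group of rank $r$, so
a homomorphism $\rho$ as above exists. By Lemma 9 we can make the vertical
flow on $M_Y$ ergodic. In particular $M$ is connected.

If $G$ is discrete, then $M_Y\to M$ is an unramified covering, and it is
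connected by ergodicity. Right multiplication by $G$ is simply transitive on
its fibres. This completes the proof of Theorem 1(a).

For general $G$ take a horizontal segment $I\subset M$ and trivialize the
flat bundle $M_Y$ over it. Almost every orbit meets $I\times G$. The first
return map is $(x,g)\mapsto(Tx,\varphi(x)g)$, where $T$ is an interval
exchange. The element $\varphi(x)$ is the holonomy of the loop formed by the
trajectory from $x$ to $Tx$ and a subsegment of $I$, so it is constant on each
of finitely many intervals. This map is ergodic because the flow is.

Conversely, suppose that such a skew product is ergodic. Then $G$ is amenable
by [Zi]. Let $H$ be the closed subgroup generated by the finitely many values
of $\varphi$. Every function of the coset $Hg$ is invariant, so $H=G$. This
proves Theorem 1(b). \hfill $\square$

{\bf Final remarks}. For a group with $r$ generators our quadratic
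differential has at most $4r+4$ singularities of odd order. So the translation
surface in Theorem 1(a) has genus at most $4r+1$. Its vertical foliation is
the kernel of a harmonic $1$-form. The vector field dual to this form with
respect to an analytic area form has the same nonsingular orbits. Hence every
finitely generated amenable group is also the deck group of an ergodic lift of
a real analytic area preserving flow on a closed surface.

Points of angle $\pi$ cannot be excluded from Theorem 2, since a half
translation torus without them is flat and its leaves lift to straight lines.
We do not know whether four is the least possible number. Our theorems give
one ergodic direction on a specially chosen surface, and make no claim about
almost every direction. We also do not know whether the interval exchange in
Theorem 1(b) can always be taken to be a rotation.

\end{document}
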